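# Complete classification of the finite-volume solutions of the Liouville and Choquard–Liouville equations in dimensions three and four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all finite-volume solutions of the constant positive $Q$-curvature equation on $\mathbb R^3$ and $\mathbb R^4$, and of its conformally invariant Choquard analogue, with no growth or symmetry assumption. A non-spherical solution is determined, up to translation, by its volume and its quadratic part at infinity. We find exactly which pairs occur, including degenerate quadratic parts. In every dimension $n\ge5$, the volume and the polynomial part no longer determine the solution. The main tool is a comparison principle in Fourier space.

## 1. Introduction

Let $n\ge1$, $0\le\mu<n$ and $\kappa=n-\mu/2$. We study distributional solutions, in the sense of [GM, H2], of
$$(-\Delta)^{n/2}u=(n-1)!\,F(u)\quad\text{in }\mathbb R^n,\qquad e^u\in L^n(\mathbb R^n),\tag{1}$$
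where
$$F(u)=e^{nu}\ \text{ if }\mu=0,\qquad F(u)=\big(|x|^{-\mu}*e^{\kappa u}\big)e^{\kappa u}\ \text{ if }\mu>0 .$$
Put $V=\int F(u)$. For $\mu=0$, the metric $e^{2u}|dx|^2$ has constant $Q$-curvature and volume $V$. For every $\mu$ there are the *spherical solutions*
$$\log\frac{2d}{d^2+|x-x_0|^2}+c_{n,\mu},\qquad d>0,\ x_0\in\mathbb R^n,$$
where the constant is chosen so that $V=|\mathbb S^n|$.

### Previously known results

We use the following theorem. For $\mu=0$ it is due to Lin [L], Martinazzi [M], Jin–Maalaoui–Martinazzi–Xiong [JMMX] and Hyder [H2]. For $\mu>0$ it is due to Gluck and Marasinghe [GM, §§2–3].

**Theorem A.** *Every solution of (1) is smooth and bounded above, and*
$$u(x)=p(x)+\frac2{|\mathbb S^n|}\int\log\frac{1+|y|}{|x-y|}\,F(u)(y)\,dy,\tag{2}$$
*where $p$ is a polynomial of degree at most $n-1$ that is bounded above. Moreover $u=p-\frac{2V}{|\mathbb S^n|}\log|x|+o(\log|x|)$ at infinity. Conversely, if $e^u\in L^n$ and (2) holds with $\deg p\le n-1$, then $u$ solves (1).*

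Beyond this, the following was known.

* For $\mu=0$, a solution with constant $p$ is spherical [CL, L, WX, M, JMMX, H2]. For $\mu>0$ this is proved in [HN] under the assumption $e^{\kappa u}\in L^1$, and in [GM] under the assumption $V>\frac{n-\mu}{2n-\mu}|\mathbb S^n|$.
* For $\mu=0$ and $n=3,4$, non-spherical solutions have $V<|\mathbb S^n|$ [L, JMMX].
* For $\mu=0$, Chang and Chen [CC] constructed non-spherical solutions. Wei and Ye [WY] constructed at least one solution on $\mathbb R^4$ for each negative definite quadratic $p$ and each $V<|\mathbb S^4|$. See [HM, H1] for other dimensions.

To my knowledge, no uniqueness theorem for the non-spherical solutions was known, even for $\Delta^2u=6e^{4u}$ on $\mathbb R^4$. Nor was it known which volumes occur for degenerate $p$. Gluck and Marasinghe ask how much of the local theory extends to $\mu>0$.

### New results

For a symmetric matrix $A\ge0$ and $V>0$, let $\mathcal S(A,V)$ be the set of continuous functions $u$, bounded above, such that $e^u\in L^n$, $\int F(u)=V$, and (2) holds with $p(x)=c-\langle Ax,x\rangle$ for some constant $c$.

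**Theorem 1.** *Let $n\ge1$, $0\le\mu<n$ and $k=\dim\ker A$.*

*(i) If $A\ne0$, then $\mathcal S(A,V)$ is nonempty if and only if*
$$\frac{2k-\min\{k,\mu\}}{2n-\mu}<\frac V{|\mathbb S^n|}<1.\tag{3}$$
*In that case it contains exactly one even function $u_{A,V}$, and*
$$\mathcal S(A,V)=\{u_{A,V}(\cdot-a):a\in\ker A\}.$$

*(ii) $\mathcal S(0,V)$ is empty unless $V=|\mathbb S^n|$, and then it consists of the spherical solutions.*

A polynomial of degree at most $3$ that is bounded above has the form $c-\langle A(x-x_0),x-x_0\rangle$ with $A\ge0$. So Theorems A and 1 give the main result.

**Theorem 2 (complete classification).** *Let $n\in\{3,4\}$ and $0\le\mu<n$. The solutions of (1) are exactly the spherical solutions and the functions $u_{A,V}(\cdot-x_0)$, where $x_0\in\mathbb R^n$, $A\ge0$, $A\neq0$, and $V$ satisfies (3). For $n\ge5$, the same list gives all solutions with $\deg p\le2$.*

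The restriction on the dimension is necessary.

**Proposition 3.** *For every $n\ge5$ and $0\le\mu<n$, there are two solutions of (1) that have the same $p$ and $V$ and are not translates of each other.*

We note four consequences of Theorem 1.

1. By uniqueness, $u_{A,V}(\lambda Ox)+\log\lambda=u_{\lambda^2O^TAO,V}(x)$ for $\lambda>0$ and $O$ orthogonal. So $u_{A,V}$ has all the symmetries of $A$. For $n=3,4$, the non-spherical solutions modulo similarities are in bijection with the tuples $(a_1,\dots,a_n,V)$ such that $1=a_1\ge\dots\ge a_n\ge0$ and (3) holds, where $k$ counts the zero entries.
2. For $\mu=0$ and $V<|\mathbb S^n|$, Hyder and Martinazzi [HM, §1] ask whether integrability at infinity of $e^{np}|x|^{-2nV/|\mathbb S^n|}$ suffices for existence. It does not. For quadratic $p$ their condition is $V>\frac k{2n}|\mathbb S^n|$, while the sharp condition is $V>\frac kn|\mathbb S^n|$.
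3. Ahrend and Lenzmann [AL] ask whether solutions of $(-\Delta)^{1/2}w=Ke^w$ on $\mathbb R$ are determined by $\int Ke^w$. The answer is yes in the Gaussian case $K=e^{-x^2}$, since $w-x^2\in\mathcal S(1,V)$ by [AL, §2].
4. Part (ii) removes the lower bound on $V$ from the classification in [GM]. Its proof uses neither moving planes nor moving spheres.

**Method.** We write the problem as a fixed point equation $g=T_Ag$ for the Fourier transform $g$ of $F(u)/V$. We show that $m\ge|g|$ implies $T_Am\ge|T_Ag|$. This step adapts Ginibre's duplication of variables [G], in the form with phases due to Messager, Miracle-Solé and Pfister [MMP]. It follows that the radially nonincreasing envelope of any two solutions is a subsolution. A Pohozaev inequality for subsolutions then forces equality in the comparison, so both solutions agree with the envelope up to translation.

## 2. The equation in Fourier space

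Put
$$q=n/\kappa\in[1,2),\qquad b=2\kappa V/|\mathbb S^n|.$$
From now on $A$ denotes $\kappa$ times the matrix in Theorem 1, and $P_A(x)=\langle Ax,x\rangle$. We write $\mathcal S$ for the solution set. Condition (3) becomes
$$2k-\min\{k,\mu\}<b<2\kappa.\tag{4}$$

Let $I\phi=|x|^{-\mu}*\phi$, which is the constant $\int\phi$ if $\mu=0$. Let $D(\phi,\psi)=\int\psi\,I\phi$. The form $D$ is positive semidefinite, and $I:L^q\to L^{q'}$ is bounded by the Hardy–Littlewood–Sobolev inequality. If $\phi\in L^q\cap L^\infty$, then $I\phi$ is bounded and continuous. For $0<\phi\in L^q$ define the probability density
$$\rho[\phi]=\frac{\phi\,I\phi}{D(\phi,\phi)}.$$
This map is continuous from $L^q$ to $L^1$. For every $\mu\in[0,n)$ we have $F(u)/V=\rho[e^{\kappa u}]$.

Write $\hat\rho(\xi)=\int e^{-ix\cdot\xi}\rho\,dx$ and $d\sigma=|\mathbb S^{n-1}|^{-1}|\xi|^{-n}d\xi$. A *symbol* is a bounded measurable function $g$ with $g(-\xi)=\overline{g(\xi)}$ and $\int_{|\xi|>1}|g|\,d\sigma<\infty$. It defines a continuous real function of at most linear growth,
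$$W_g(x)=\int(1-e^{ix\cdot\xi})\,g(\xi)\,d\sigma(\xi).$$
For real $g$ this equals $\int(1-\cos x\cdot\xi)\,g\,d\sigma$, which is monotone in $g$. We will use the identity
$$\int e^{-t|x-y|^2}\rho(y)\,dy=(4\pi t)^{-n/2}\int e^{-|\xi|^2/4t}e^{ix\cdot\xi}\hat\rho(\xi)\,d\xi.\tag{5}$$

**Lemma 4.** *If $\rho$ is a bounded probability density, then $\hat\rho$ is a symbol and*
$$W_{\hat\rho}(x)=\int\log\frac{|x-y|}{|y|}\,\rho(y)\,dy.$$
*Moreover $W_{\hat\rho}(x)\le\log(1+|x|)+C$, and $W_{\hat\rho}(x)/\log|x|\to1$ as $|x|\to\infty$.*

*Proof.* Since $\hat\rho\in L^2$, it is a symbol. For the formula, write
$$\log\frac{|x-y|}{|y|}=\frac12\int_0^\infty\big(e^{-t|y|^2}-e^{-t|x-y|^2}\big)\frac{dt}t,$$
and use (5), Fubini's theorem, and
$$\frac12\int_0^\infty(4\pi t)^{-n/2}e^{-|\xi|^2/4t}\frac{dt}t=|\mathbb S^{n-1}|^{-1}|\xi|^{-n}.$$
As $\rho$ is bounded, $W_{\hat\rho}(x)=\int\log\frac{1+|x-y|}{1+|y|}\rho(y)\,dy+O(1)$. This logarithm has absolute value at most $\log(1+|x|)$. That gives the upper bound, and the limit follows by dominated convergence. ∎

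Define
$$\phi_{A,g}=\exp(-P_A-bW_g).$$
Call $(A,g)$ *admissible* if $(1+P_A)\phi_{A,g}\in L^q\cap L^\infty$. In that case put
$$\rho_{A,g}=\rho[\phi_{A,g}],\qquad T_Ag=\hat\rho_{A,g}.$$
The density $\rho_{A,g}$ is positive, bounded and continuous, and $\int P_A\,\rho_{A,g}<\infty$. A *fixed point* of $T_A$ is a symbol $g$ such that $(A,g)$ is admissible and $T_Ag=g$. Writing $g_t(\xi)=g(t\xi)$, we have
$$\phi_{A/t^2,\,g_t}(x)=\phi_{A,g}(x/t),\qquad T_{A/t^2}\,g_t=(T_Ag)_t.\tag{6}$$

Let $\mathcal M$ be the set of continuous symbols $m\ge0$ that satisfy $m(0)=1$, are nonincreasing along rays from the origin, and tend to $0$ at infinity.

If $A>0$, every pair $(A,g)$ is admissible. More generally,
$$(A,g)\text{ is admissible if }bq>k\text{ and either }g\in\mathcal M\text{ or }g=\hat\rho\text{ as in Lemma 4.}\tag{7}$$
For this it suffices that $\liminf W_g/\log|x|\ge1$. For $g=\hat\rho$ this is Lemma 4. For $g\in\mathcal M$ and $\varepsilon>0$, we have $g\ge(1-\varepsilon)\hat\rho$ when $\rho$ is a product of Fejér kernels with $\hat\rho$ supported in a small ball. Hence $W_g\ge(1-\varepsilon)W_{\hat\rho}$.

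**Lemma 5.** *The map $u\mapsto\widehat{F(u)}/V$ is a bijection from $\mathcal S$ onto the set of fixed points of $T_A$. If these sets are nonempty, then $bq>k$.*

*Proof.* For $u\in\mathcal S$, the density $\rho=F(u)/V$ is bounded. By (2) and Lemma 4, $e^{\kappa u}$ is a multiple of $\phi_{A,\hat\rho}\ge c\,e^{-P_A}(1+|x|)^{-b}$. Since $e^{\kappa u}\in L^q$, we get $bq>k$. By (7), $\hat\rho$ is a fixed point.

Conversely, let $g$ be a fixed point. Exactly one constant $c$ makes $u=\kappa^{-1}\log\phi_{A,g}+c$ satisfy $\int F(u)=V$. Lemma 4 shows that $u\in\mathcal S$. ∎

## 3. The comparison principle

**Proposition 6.** *Let $(A,m)$ and $(B,g)$ be admissible, with $A\ge B\ge0$ and $m\ge|g|$. Put $\rho_1=\rho_{A,m}$ and $\rho_2=\rho_{B,g}$.*

*(a) $T_Am\ge|T_Bg|$.*

*(b) For $v\in\mathbb R^n$, $\int(v\cdot x)^2\rho_1\le\int(v\cdot x)^2\rho_2$ whenever both sides are finite.*

*(c) If equality holds in (a) at some $\xi\ne0$, or in (b) for some $v\ne0$, then $g(\xi)=e^{-ia\cdot\xi}m(\xi)$ a.e., for some $a\in\mathbb R^n$.*

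*Proof.* Call a real symmetric kernel $L$ *psd* if all finite sums $\sum c_ic_jL(x_i,x_j)$ are nonnegative. Kernels $h(x)h(y)$ are psd. The class is closed under sums, products, exponentials and pointwise limits. A continuous integrable psd kernel has nonnegative integral. Write $\phi_1=\phi_{A,m}$ and $\phi_2=\phi_{B,g}$.

*Step 1: the kernel $\Phi(x,y)=\phi_1(x-y)\phi_2(x+y)$.* The Gaussian factor is psd, because
$$-P_A(x-y)-P_B(x+y)=-P_{A+B}(x)-P_{A+B}(y)+2\langle(A-B)x,y\rangle.$$
Write $g=|g|e^{i\theta}$, $c_\xi(x)=\cos(\xi\cdot x+\theta(\xi)/2)$ and $s_\xi(x)=\sin(\xi\cdot x+\theta(\xi)/2)$. Let $\chi$ be even, with $0\le\chi\le1$ and $\int\chi\,d\sigma<\infty$. Up to an additive constant, $-W_{\chi m}(x-y)-W_{\chi g}(x+y)$ equals
$$\begin{aligned}H_\chi(x,y)&=\int\big[m\cos\xi\cdot(x-y)+\operatorname{Re}\big(e^{i\xi\cdot(x+y)}g\big)\big]\chi\,d\sigma\\&=\int\big[(m+|g|)\,c_\xi(x)c_\xi(y)+(m-|g|)\,s_\xi(x)s_\xi(y)\big]\chi\,d\sigma.\end{aligned}\tag{8}$$
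This kernel is bounded, continuous and psd.

Fix $\chi_0=\min\{|\xi|,|\xi|^{-1}\}$ and put $H=H_{\chi_0}$. Apply (8) with $\chi=(1-\chi_0)\mathbf 1_{\{1/j<|\xi|<j\}}$, exponentiate, and let $j\to\infty$. This shows that $\Phi e^{-bH}$ is psd. In particular $\Phi$ is psd.

*Step 2: the nonlocal factor.* Let $r(x)=(\varepsilon+|x|^2)^{-\mu/2}$. Then
$$r(s-t)r(s+t)=\sum_{j\ge0}c_j\,(2s\cdot t)^{2j}(\varepsilon+|s|^2+|t|^2)^{-\mu-2j},\qquad c_j\ge0.$$
This kernel is psd, since negative powers of $\varepsilon+|s|^2+|t|^2$ are positive mixtures of the kernels $e^{-\tau|s|^2}e^{-\tau|t|^2}$. A change of variables gives
$$(r*\phi_1)(x-y)\,(r*\phi_2)(x+y)=2^n\iint r(s-t)r(s+t)\,\Phi(x-s,y-t)\,ds\,dt,$$
and the integral converges absolutely. For any points $x_i$ and reals $d_i$, the kernel $\sum d_id_j\Phi(x_i-s,x_j-t)$ is psd in $(s,t)$. Hence the left side is psd. Letting $\varepsilon\to0$ shows that $I\phi_1(x-y)\,I\phi_2(x+y)$ is psd. Together with Step 1,
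$$K(x,y):=2^n\rho_1(x-y)\rho_2(x+y)=K'(x,y)\,e^{bH(x,y)},$$
where $K'$ is continuous, pointwise positive and psd.

*Step 3: the inequalities.* Let $Q(h)=\iint K(x,y)h(x)h(y)\,dx\,dy$ for continuous $h$. It is nonnegative whenever it converges absolutely. Under the probability density $K$, the variables $x-y$ and $x+y$ have densities $\rho_1$ and $\rho_2$.

For $h(x)=\sin(\xi\cdot x+\beta/2)$ we have $2h(x)h(y)=\cos\xi\cdot(x-y)-\cos(\xi\cdot(x+y)+\beta)$. Since $\rho_1$ is even,
$$2Q(h)=\hat\rho_1(\xi)-\operatorname{Re}\big(e^{-i\beta}\hat\rho_2(\xi)\big).$$
Choosing $\beta=\arg\hat\rho_2(\xi)$ gives (a). For $h(x)=v\cdot x$ we get
$$4Q(h)=\int(v\cdot x)^2\rho_2-\int(v\cdot x)^2\rho_1,$$
which gives (b).

*Step 4: equality.* Suppose $Q(h)=0$ for a continuous $h\not\equiv0$. By (8), $H(x,y)=\langle\Lambda(x),\Lambda(y)\rangle$ for a bounded continuous map $\Lambda:\mathbb R^n\to L^2(\sigma;\mathbb R^2)$, and
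$$\|\Lambda(x)-\Lambda(y)\|^2=2\int\big(1-\cos\xi\cdot(x-y)\big)\big(m-\operatorname{Re}(e^{i\xi\cdot(x+y)}g)\big)\chi_0\,d\sigma.$$
If this vanishes for some $x\ne y$, then (c) holds with $a=x+y$.

Otherwise the coordinates $\Lambda_l$ of $\Lambda$ in an orthonormal basis separate points. The kernel $L=K'(x,y)h(x)h(y)$ is integrable and psd. In $0=\iint Le^{bH}$, expand the exponential and $H=\sum_l\Lambda_l(x)\Lambda_l(y)$; this is justified because $\Lambda$ is bounded. Every term is nonnegative. Therefore $\iint L\,w(x)w(y)=0$ for every monomial $w$ in the $\Lambda_l$, including $w=1$. By Cauchy–Schwarz, $\iint L\,w(x)\tilde w(y)=0$ for all monomials $w,\tilde w$.

These products span a unital algebra of bounded continuous functions that separates the points of $\mathbb R^{2n}$. Such an algebra determines finite signed measures [EK, Ch. 3, Thm. 4.5]. So $L\equiv0$, which contradicts $K'>0$ and $h\not\equiv0$. ∎

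**Corollary 7.** *If $(A,m)$ is admissible and $m\ge0$ is nonincreasing along rays, then $T_Am\in\mathcal M$.*

*Proof.* For $t\ge1$, part (a) and (6) give $T_Am\ge|T_{A/t^2}m_t|=|(T_Am)_t|$. The remaining properties hold for the Fourier transform of any bounded probability density. ∎

## 4. Two Pohozaev identities

**Lemma 8.** *Let $g$ be a fixed point of $T_A$, with $\phi=\phi_{A,g}$ and $\rho=\rho_{A,g}$. Let $\gamma$ be the law of $x-y$ under the probability density*
$$G(x,y)=\frac{\phi(x)\phi(y)|x-y|^{-\mu}}{D(\phi,\phi)}.$$
*Then $|g(\xi)|\le C/|\xi|$ and $\int Ax\,\rho\,dx=0$. If $\Pi$ is an orthogonal projection commuting with $A$, and $\Theta(z)=|\Pi z|^2/|z|^2$, then*
$$2\operatorname{rank}\Pi=4\int\langle Ax,\Pi x\rangle\rho+b\iint\Theta(x-y)\rho(x)\rho(y)+\mu\int\Theta\,d\gamma.\tag{9}$$
*In particular, for $\Pi=\mathrm{Id}$,*
$$4\int P_A\,\rho=2\kappa-b.\tag{10}$$

*Proof.* First, $W=W_g$ is $C^1$ with bounded gradient. For $n\ge2$ this follows from $\nabla W=(x/|x|^2)*\rho$ and $\rho\in L^1\cap L^\infty$. For $n=1$ the same formula holds as a principal value and gives $W'\in L^2$. Then $\phi'=-(2Ax+bW')\phi\in L^q\cap L^2$, so $\phi'I\phi+\phi I\phi'\in L^2$. Thus $\rho\in H^1(\mathbb R)$ and $g\in L^1$, and the claim follows from the definition of $W_g$.

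Admissibility now gives $\nabla\phi\in L^q$. Hence $\nabla\rho\in L^1$ and $|g|\le C/|\xi|$.

For $X\in C_c^\infty(\mathbb R^n;\mathbb R^n)$ put
$$\Theta_X(x,y)=\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^2}.$$
Change both variables in $D(\phi,\phi)$ by $\mathrm{id}+tX$ and differentiate at $t=0$. The derivative of the integrand is bounded by a constant times $G$. Both marginals of $G$ equal $\rho$, and symmetrization gives $2\int(X\cdot\nabla W)\rho=\iint\Theta_X\,\rho(x)\rho(y)$. We obtain
$$2\int\rho\operatorname{div}X=4\int\langle Ax,X\rangle\rho+b\iint\Theta_X\,\rho(x)\rho(y)+\mu\iint\Theta_X\,G.$$
Apply this to $X(x)=\zeta(x/R)Y(x)$, where $\zeta$ is a cutoff and $Y$ is a constant vector or $Y(x)=\Pi x$. These fields are uniformly Lipschitz for $R\ge1$, and $|\langle Ax,X\rangle|\le C(1+P_A)$. Dominated convergence as $R\to\infty$ proves both identities. ∎

For $m\in\mathcal M$ and $\omega\in\mathbb S^{n-1}$, let $\nu_\omega$ be the atomless probability measure on $(0,\infty)$ with $\nu_\omega((r,\infty))=m(r\omega)$. Let $\nu$ be the law of $r\omega$ when $\omega$ is uniform and $r$ has law $\nu_\omega$. Then $\int m\,d\nu=\frac12$.

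**Lemma 9.** *If $m\in\mathcal M$ and $(A,m)$ is admissible, then*
$$4\int P_A\,\rho_{A,m}=2\kappa-b+2b\int(T_Am-m)\,d\nu.\tag{11}$$

*Proof.* Polar coordinates and Fubini's theorem give
$$W_m(tx)=\int_0^t\int(1-\cos(s\,x\cdot\xi))\,d\nu(\xi)\,\frac{ds}s.$$
So $\phi=\phi_{A,m}$ is nonincreasing along rays, and $0\le t\,\partial_tW_m(tx)\le2$. By admissibility we may take the right derivative at $t=1$ of the constant function $t^{2\kappa}D(\phi(t\cdot),\phi(t\cdot))$. This gives
$$2\kappa=4\int P_A\,\rho_{A,m}+2b\int(1-T_Am)\,d\nu.$$
Now use $\int m\,d\nu=\frac12$. ∎

## 5. Uniqueness

Let $g$ and $h$ be fixed points of $T_A$. Define
$$g^*(\xi)=\sup_{t\ge1}|g(t\xi)|,\qquad m=\max\{g^*,h^*\}.$$
The functions $g$ and $h$ are continuous, bounded by $1$, equal to $1$ at the origin, and $O(1/|\xi|)$. Hence $g^*,h^*,m\in\mathcal M$. By Lemma 5 and (7), $(A,m)$ is admissible.

For $t\ge1$ we have $A\ge A/t^2$ and $m\ge|g_t|$. Proposition 6 and (6) give $T_Am\ge|T_{A/t^2}g_t|=|g_t|$, and likewise for $h$. Therefore
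$$T_Am\ge m.\tag{12}$$

**The case $A\ne0$.** By (10), (11) and (12),
$$4\int P_A\,\rho_{A,m}\ \ge\ 2\kappa-b\ =\ 4\int P_A\,\rho_{A,g}.$$
Write $P_A=\sum_j(v_j\cdot x)^2$ with all $v_j\neq0$. Proposition 6(b) gives the opposite inequality term by term, so each term is an equality. By Proposition 6(c), $g=e^{-ia\cdot\xi}m$ for some $a$.

Thus $\rho_{A,g}(\cdot+a)$ is even, and $Aa=\int Ax\,\rho_{A,g}=0$ by Lemma 8. In the same way $h=e^{-ia'\cdot\xi}m$ with $Aa'=0$.

So any two elements of $\mathcal S$ are translates, along $\ker A$, of one even function. Such translations preserve $\mathcal S$. A probability density cannot be even about two different points, so the even element is unique. This proves the uniqueness statement of Theorem 1(i).

**The case $A=0$.** By (10), $b=2\kappa$, that is, $V=|\mathbb S^n|$. Given $g$, choose $\xi_0$ with $g^*(\xi_0)=\frac12$. Let $h$ correspond to a spherical solution, dilated so that $h^*(\xi_0)=\frac12$.

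By (11) and (12), $T_0m=m$ holds $\nu$-a.e. So for a.e. $\omega$, the two functions agree at $r\omega$ for all $r$ in the closed set $\{0\}\cup\operatorname{supp}\nu_\omega$. For any other $r$, let $r_0<r$ be the largest point of that set below $r$. By Corollary 7,
$$m(r\omega)=m(r_0\omega)=T_0m(r_0\omega)\ge T_0m(r\omega).$$
By (12) and continuity, $T_0m=m$ everywhere.

The suprema defining $g^*(\xi_0)$ and $h^*(\xi_0)$ are attained. So there are $s,t\ge1$ with $|g_s(\xi_0)|=|h_t(\xi_0)|=T_0m(\xi_0)$. Both $g_s$ and $h_t$ are fixed points of $T_0$. Proposition 6(c) gives $g_s=e^{-ia\cdot\xi}m$ and $h_t=e^{-ia'\cdot\xi}m$. Hence $g$ comes from a translate and dilate of a spherical solution. This proves Theorem 1(ii). ∎

## 6. The exact range of volumes

Let $A\ne0$ and let $\Pi$ be the orthogonal projection onto $\ker A$. Write $z'=\Pi z$, $z''=z-z'$ and $\Theta=|z'|^2/|z|^2$. Note that
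$$\operatorname{div}_{z'}\big(z'|z|^{-\mu}\big)=(k-\mu\Theta)|z|^{-\mu}.\tag{13}$$

### 6.1. Necessity of (4)

Suppose $T_A$ has a fixed point. Then (10) gives $b<2\kappa$. The lower bound in (4) is trivial if $k=0$, so let $k\ge1$. Since $\Theta<1$ a.e., (9) gives
$$2k<b+\mu\int\Theta\,d\gamma.$$
The last term is at most $\mu$. We show that it is also at most $k$. For $\mu>0$, the kernel (13) equals
$$\frac1{\Gamma(\mu/2)}\int_0^\infty\Big(-\frac1{2t}\Delta_{z'}e^{-t|z|^2}\Big)t^{\mu/2-1}\,dt.$$
Each function in parentheses has nonnegative Fourier transform, and the corresponding integral of absolute values is at most $(k+\mu)|z|^{-\mu}$. Integrating against $\phi(x)\phi(y)$ with $z=x-y$ gives $\int(k-\mu\Theta)\,d\gamma\ge0$. This proves (4).

### 6.2. Existence for $A>0$

Let $0<b<2\kappa$ and $\delta=(2\kappa-b)/4$. We first show that
$$m\in\mathcal M,\quad T_Am\ge m\quad\Longrightarrow\quad\int_{|\xi|>1}T_Am\,d\sigma\le C,\tag{14}$$
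with $C$ independent of $m$.

For $t\ge1$ we have $T_{tA}m\ge T_Am\ge m$. So (11) gives $t\int P_A\,\rho_{tA,m}\ge\delta$. The function $Z(t)=D(\phi_{tA,m},\phi_{tA,m})$ therefore satisfies
$$\frac{Z'(t)}{Z(t)}=-2\int P_A\,\rho_{tA,m}\le-\frac{2\delta}t.$$
By Cauchy–Schwarz for $D$,
$$\int e^{-(t-1)P_A}\rho_{A,m}=\frac{D(\phi_{tA,m},\phi_{A,m})}{Z(1)}\le\Big(\frac{Z(t)}{Z(1)}\Big)^{1/2}\le t^{-\delta}.$$
Since $P_A\le\|A\||x|^2$ and $T_Am\ge0$, identity (5) gives
$$\int_{R<|\xi|<2R}T_Am\,d\sigma\le C\int e^{-R^2|x|^2}\rho_{A,m}\le C\big(1+R^2/\|A\|\big)^{-\delta}.$$
Summing over dyadic $R\ge1$ proves (14).

Now put $m^{(0)}=0$ and $m^{(j+1)}=T_Am^{(j)}$. By Proposition 6 and Corollary 7, this sequence is nondecreasing and lies in $\mathcal M$ for $j\ge1$. By (14), its limit $m$ is a symbol. The functions $\phi_{A,m^{(j)}}\le e^{-P_A}$ converge to $\phi_{A,m}$ in $L^q$. Hence $T_Am=m$, and $m\in\mathcal M$.

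By induction, each $m^{(j)}$ is nondecreasing in $A$. So the same is true of $m$.

### 6.3. Existence for $1\le k\le n-1$

Assume (4). For $0<\varepsilon\le1$, let $m_\varepsilon$ denote the fixed point just constructed for $A+\varepsilon\,\mathrm{Id}$. Let $\phi_\varepsilon,\rho_\varepsilon,\gamma_\varepsilon$ be the associated objects, and put $Z_\varepsilon=D(\phi_\varepsilon,\phi_\varepsilon)$.

As $\varepsilon\downarrow0$, the functions $m_\varepsilon$ decrease to a symbol $m_0$. Also $\phi_\varepsilon\uparrow\phi_0=\phi_{A,m_0}$ and $Z_\varepsilon\uparrow Z_0\le\infty$.

Suppose $Z_0<\infty$. By monotone convergence, $\rho_\varepsilon\to\phi_0I\phi_0/Z_0$ in $L^1$. So $m_0$ is the Fourier transform of this density, and $m_0\in\mathcal M$. Since (4) implies $b>k$, the pair $(A,m_0)$ is admissible by (7). Thus $m_0$ is the required fixed point.

It remains to rule out $Z_0=\infty$. We show that in this case (9) contradicts (4).

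*The mass spreads along $\ker A$.* For every ball $B$, Cauchy–Schwarz gives
$$\int_B\rho_\varepsilon\le\frac{D(\mathbf 1_B,\phi_\varepsilon)}{Z_\varepsilon}\le\Big(\frac{D(\mathbf 1_B,\mathbf 1_B)}{Z_\varepsilon}\Big)^{1/2}\to0,\tag{15}$$
uniformly over balls of a fixed radius. By (10), $\int|x''|^2\rho_\varepsilon\le C$. So if $\pi_\varepsilon$ is either $\gamma_\varepsilon$ or the law of $x-y$ under $\rho_\varepsilon(x)\rho_\varepsilon(y)$, then
$$\int_{|z|>R}(1-\Theta)\,d\pi_\varepsilon\le C/R^2.\tag{16}$$
From (15) and (16),
$$\iint\Theta(x-y)\rho_\varepsilon(x)\rho_\varepsilon(y)\to1.\tag{17}$$

*The potential becomes flat.* By (15) and (5), $m_0=0$ a.e. Also $m_\varepsilon\le m_1$, and $m_1\in L^1$ because it is the nonnegative Fourier transform of a bounded density. Dominated convergence gives
$$\eta_\varepsilon:=\|\nabla W_{m_\varepsilon}\|_\infty\le\int|\xi|\,m_\varepsilon\,d\sigma\to0.$$
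Let $v$ be a unit eigenvector of $A$ with eigenvalue $a$. Multiply
$$\partial_v\phi_\varepsilon=-\big(2(a+\varepsilon)\,v\cdot x+b\,\partial_vW_{m_\varepsilon}\big)\phi_\varepsilon$$
by $\partial_v\phi_\varepsilon$ and integrate the first term by parts. This gives
$$\|\partial_v\phi_\varepsilon\|_2^2\le(a+\varepsilon)\|\phi_\varepsilon\|_2^2+b\eta_\varepsilon\|\phi_\varepsilon\|_2\|\partial_v\phi_\varepsilon\|_2,$$
and hence
$$\|\partial_v\phi_\varepsilon\|_2\le\big(\sqrt{a+\varepsilon}+b\eta_\varepsilon\big)\|\phi_\varepsilon\|_2.\tag{18}$$

*The limit of $\gamma_\varepsilon$.* Write $d\gamma_\varepsilon=\lambda_\varepsilon E_\varepsilon(z)|z|^{-\mu}dz$, where
$$E_\varepsilon(z)=\|\phi_\varepsilon\|_2^{-2}\int\phi_\varepsilon(y+z)\phi_\varepsilon(y)\,dy.$$
By (18), the functions $E_\varepsilon$ are uniformly Lipschitz, and their derivatives along $\ker A$ tend to $0$ uniformly. Since $E_\varepsilon(0)=1$, the constants $\lambda_\varepsilon$ are bounded. Along a subsequence, $\lambda_\varepsilon\to\lambda$ and $E_\varepsilon\to E$ locally uniformly, where $E=E(z'')$ and $E(0)=1$.

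The measure $d\gamma_0=\lambda E(z'')|z|^{-\mu}dz$ has mass $\vartheta\le1$. By (16),
$$\int(1-\Theta)\,d\gamma_\varepsilon\to\int(1-\Theta)\,d\gamma_0.$$
If $\lambda=0$, then $\mu\int\Theta\,d\gamma_\varepsilon\to\mu$. If $\lambda>0$, the finiteness of $\gamma_0$ forces $\mu>k$. Then (13) has zero integral in $z'$ for each $z''\ne0$, so $\mu\int\Theta\,d\gamma_0=k\vartheta$. Hence
$$\mu\int\Theta\,d\gamma_\varepsilon\to\mu-(\mu-k)\vartheta\ge k.$$
In both cases the limit is at least $\min\{k,\mu\}$.

Now apply (9) with the matrix $A+\varepsilon\,\mathrm{Id}$ and the projection $\Pi$. Drop its first term, which is nonnegative, and use (17). We get $2k\ge b+\min\{k,\mu\}$, contrary to (4).

This completes the proof of Theorem 1, and hence of Theorem 2. ∎

## 7. Proof of Proposition 3

Let $n\ge5$ and $V=|\mathbb S^n|/\kappa$, so that $b=2$. For $M\ge1$ and $R\ge8M$, put $x_*=(R,0,\dots,0)$ and
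$$P(x)=R^{-2}(x_1^2-R^2)^2+x_2^2+\dots+x_n^2.$$
Then $P\ge\operatorname{dist}(x,\{\pm x_*\})^2$, and $P\le9$ on $B_1(x_*)$.

Let $\mathcal C$ be the set of probability measures $\lambda$ with $\int|y-x_*|\,d\lambda\le M$. It is convex and weakly compact. For $\lambda\in\mathcal C$ put
$$\phi_\lambda(x)=\exp\Big(-P(x)-2\int\log|x-y|\,d\lambda(y)\Big).$$
The constants below are independent of $M$, $R$ and $\lambda$.

Jensen's inequality gives $\phi_\lambda\ge c(1+M)^{-2}$ on $B_1(x_*)$. Hence $D(\phi_\lambda,\phi_\lambda)^{1/2}\ge c(1+M)^{-2}$. It also gives
$$\phi_\lambda(x)\le e^{-P(x)}\Big(1+\int\frac{d\lambda(y)}{|x-y|^2}\Big)\exp\Big(-2\int\log^+|x-y|\,d\lambda(y)\Big).\tag{19}$$
Since $n\ge5$, the middle factor is bounded in $L^2$ on unit balls, uniformly. Since $\lambda(B_{R/2}(x_*))\ge\frac34$, the last factor is at most $(R/2)^{-3/2}$ on $\{x_1\le0\}$. So, with $w(x)=|x-x_*|\,\mathbf 1_{\{|x-x_*|>M/2\}}$,
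$$\|w\phi_\lambda\|_q\le C(e^{-M}+R^{-1/2}).$$
By the Cauchy–Schwarz and Hardy–Littlewood–Sobolev inequalities,
$$\int|x-x_*|\,\rho[\phi_\lambda]\le\frac M2+\frac{D(w\phi_\lambda,\phi_\lambda)}{D(\phi_\lambda,\phi_\lambda)}\le\frac M2+C(1+M)^2(e^{-M}+R^{-1/2}).$$
Choose $M$ large and then $R$ large, so that the right side is at most $M$. Then $\lambda\mapsto\rho[\phi_\lambda]$ maps $\mathcal C$ into itself.

This map is continuous. Indeed, weak convergence in $\mathcal C$ implies convergence of the logarithmic potentials in $L^1_{\rm loc}$. By (19) and $q<2$, the functions $\phi_\lambda$ then converge in $L^q$.

The Schauder–Tychonoff theorem gives a fixed point $\rho$. For a suitable constant $c$, the function $u=\kappa^{-1}\log\phi_\rho+c$ satisfies $e^u\in L^n$, $F(u)=V\rho$, and (2) with $p=\text{const}-P/\kappa$. Since $\deg p=4\le n-1$, it solves (1).

The function $u(-x)$ is a solution with the same $p$ and $V$. It differs from $u$, because the mean of $\rho$ lies within distance $M<R$ of $x_*$. It is not a translate of $u$, because $P(\cdot-a)-P$ is nonconstant for every $a\ne0$. ∎
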